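# Landau's law of decay for 3-D spherically symmetric compressible flows with large initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the far field of radial solutions of the 3-D isentropic Euler equations long after they have blown up. The data are any compactly supported, finite-energy perturbation of a gas at rest. They may be large and contain vacuum, and the origin belongs to the flow domain. We prove that every entropy solution converges in the wave zone to an N-wave with equal lobes, of width $\sqrt{\ln t}$ and height $1/(t\sqrt{\ln t})$, as Landau predicted in 1945. An explicit condition on the data ensures that this N-wave is nonzero. For small data, we show that the asymptotic equation which determines the classical lifespan remains valid beyond the blowup, uniformly for all time.

## §1. Introduction and main results

The subject of this paper is the isentropic Euler system in $[0,\infty)\times\mathbb R^3$ with spherical symmetry,
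$$
\begin{cases}
\partial_t\rho+\partial_rm+\dfrac{2m}{r}=0,\qquad \partial_tm+\partial_r\Big(\dfrac{m^2}{\rho}+p\Big)+\dfrac{2m^2}{r\rho}=0,\\[2mm]
U(0,r)=U_0(r)=(\rho_0,m_0)(r),
\end{cases}\tag{1.1}
$$
where $U=(\rho,m)$, $m=\rho u$, $p=\rho^\gamma/\gamma$ and $\gamma>1$. Put $\theta=(\gamma-1)/2$, $\kappa=(\gamma+1)/2$ and $c=\rho^\theta$. We assume only that $U_0$ equals $\bar U=(1,0)$ for $r>M$ and that
$$
E=\int_0^\infty e(U_0)\,r^2dr<\infty,\qquad e(U)=\frac{m^2}{2\rho}+\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)}.\tag{1.2}
$$

While the flow is smooth, its velocity potential solves a quasilinear wave equation that violates the null condition. Radial solutions of such equations with data of size $\varepsilon$ blow up at time $\exp((\tau_*+o(1))/\varepsilon)$, where $\tau_*$ is the blowup time of an asymptotic equation of Burgers type. This goes back to John [16] and Hörmander [15]. Ding, Witt and Yin [10] proved it for an equation whose coefficients depend on both the unknown and its derivatives. For blowup without symmetry see [2, 7, 17, 25]. The emerging spherical shock was constructed locally in time in [8, 27].

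It is natural to ask what becomes of the solution afterwards. Landau [19] and Whitham [26] argued that a spherical disturbance ends up as an N-wave, with two shocks near $r-t=\pm C\sqrt{\ln t}$ whose strength is of order $1/(t\sqrt{\ln t})$. In one dimension, convergence to N-waves is classical for solutions of small total variation [23].

In three dimensions, the closest result is due to Ginsberg and Rodnianski [13]. For potential flow, without symmetry, they prove that data which are close to a two-shock profile at a late time stay close to such a profile. They point out that the emergence of the profile from general data is open even in spherical symmetry. Global radial weak solutions with large data were constructed in [4, 5, 6], without a description of their large-time behavior. Here we prove Landau's law for (1.1) with no restriction on the size of the data.

We use the weak entropies of Lions, Perthame and Tadmor [22]. Let $\lambda=(1-\theta)/(2\theta)>-1/2$, and let $\nu$ be the probability measure on $(-1,1)$ proportional to $(1-s^2)^\lambda ds$. For a function $g$ on $\mathbb R$ set, with $\xi=u+cs/\theta$,
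$$
\eta^g=\rho\int g(\xi)\,d\nu,\qquad q^g=\rho\int(u+cs)g(\xi)\,d\nu,\qquad S^g=\rho c\int s\big(g(\xi)-ug'(\xi)\big)d\nu.\tag{1.3}
$$
Let $\mathcal G=\{g: g''\in C_c^\infty(\mathbb R)\}$. We call $U$ an *entropy solution* if the following hold.

- **(E1)** The map $t\mapsto U(t)$ is weakly continuous in $L^1_{\rm loc}([0,\infty);r^2dr)$, $U(0)=U_0$, and $\int e(U(t))r^2dr\le E$. Moreover $\rho\in L^{\gamma+1}_{\rm loc}([0,\infty)\times(0,\infty))$.
- **(E2)** No mass is created at the origin: $\partial_t\int_0^r\rho\,s^2ds=-r^2m$.
- **(E3)** There is a measure $\mu\ge0$ of mass at most $E$ such that, for each $g\in\mathcal G$,
$$
\partial_t(r^2\eta^g)+\partial_r(r^2q^g)=2rS^g-\mu_g\tag{1.4}
$$
weakly on $[0,\infty)\times(0,\infty)$ with data $U_0$. Here $|\mu_g|\le\|g''\|_\infty\mu$, and $\mu_g\ge0$ if $g$ is convex.

The choices $g=1$ and $g=\xi$ give (1.1). Condition (E3) says that the usual entropy inequalities hold with finite total dissipation. Such solutions exist for all data satisfying (1.2); see Proposition 3.1.

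The outgoing wave is measured by the improper integral
$$
F(t,r)=\frac12\int_r^\infty\big(s(\rho(t,s)-1)+r\,m(t,s)\big)ds.
$$
For linear sound waves, $F$ depends only on $t-r$ and is the radiation field. Our main result is the following.

**Theorem 1.1.** *Let $U$ be any entropy solution of (1.1). Then $P=\sup_{t\ge0,\,r>0}\big(F(t,r)-2E/r\big)$ is finite and nonnegative, and*
$$
\lim_{r\to\infty}\ \sup_{t\ge0}\Big|F(t,r)-\Big(P-\frac{(r-t)^2}{2\kappa\ln r}\Big)_+\Big|=0.\tag{1.5}
$$
*Let $N(t,r)=\dfrac{r-t}{\kappa\,t\ln t}$ for $|r-t|<\sqrt{2\kappa P\ln t}$, and $N=0$ otherwise. Then, for every $K>0$,*
$$
\lim_{t\to\infty}\int_{|r-t|<K\sqrt{\ln t}}\big(|\rho-1-N|+|m-N|\big)\,r\,dr=0.\tag{1.6}
$$
*Finally, $P>0$ if, for some $s>0$,*
$$
\int_s^\infty\big(2r(r-s)(\rho_0-1)+(r^2-s^2)m_0\big)dr>0.\tag{1.7}
$$

In the variables $\tau=\ln r$ and $y=t-r$, the asymptotic equation is $\partial_\tau F=\frac\kappa2(\partial_yF)^2$. Its viscosity solutions are given by the Hopf–Lax semigroup
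$$
\mathcal H_\tau G(y)=\sup_{y'}\Big(G(y')-\frac{(y-y')^2}{2\kappa\tau}\Big),
$$
which is a contraction in $L^\infty$.

**Theorem 1.2.** *Let $U_0=(1+\varepsilon n_1,\varepsilon m_1)$, where $n_1,m_1$ are bounded and vanish for $r>M$. Put $F_0(y)=\frac12\int_{|y|}^\infty(sn_1(s)-ym_1(s))ds$. For small $\varepsilon>0$, every entropy solution satisfies*
$$
\big|F(t,r)-\varepsilon\,\mathcal H_{\varepsilon\ln r}F_0(t-r)\big|\le C\varepsilon^{4/3}|\ln\varepsilon|\qquad\text{for all }t\ge0,\ r\ge1.
$$
*In particular, $P=\varepsilon\max F_0+O(\varepsilon^{4/3}|\ln\varepsilon|)$.*

**Remark 1.1.** The jumps of $N$ lie at $r=t\pm\sqrt{2\kappa P\ln t}$ and have size $\sqrt{2P/\kappa}\,/(t\sqrt{\ln t})$. Since $\int|N|\,r\,dr\to2P$, (1.6) identifies the leading term when $P>0$. General N-waves have two independent lobes. Theorem 1.1 shows that only equal lobes arise from compactly supported data.

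**Remark 1.2.** Condition (1.7) is of the type introduced by Sideris [24]. It holds for every nontrivial explosion, that is, for $\rho_0\ge1$ and $m_0\ge0$ of any size.

**Remark 1.3.** For smooth data, $\mathcal H_\tau F_0$ first becomes singular at $\tau_*=1/(\kappa\max F_0'')$. Theorem 1.2 continues the approximation underlying [10, 15, 16] past this time, through all later shock interactions.

**Remark 1.4.** Uniqueness of entropy solutions is not known, so $P$ may depend on the solution. We do not exclude $P=0$ when (1.7) fails. We do not assert that the solution is eventually piecewise smooth, and we do not describe it in a fixed ball as $t\to\infty$.

To prove the theorems we show that, between the radii $R$ and $eR$, the function $F$ follows $\mathcal H$ up to an error $R^{-\delta}$. These errors are summable. The difficulty is that only the energy is controlled, so a priori it could travel in thin pulses of large amplitude or of vacuum.

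In §2 we construct a combination of entropy determinants that is positive at every state other than $\bar U$. Near $\bar U$ this is a computation in the spirit of DiPerna [11]; its extension to all states is the main new ingredient. In §5 it yields a sharp $L^4$ estimate, and hence Burgers' equation with one entropy inequality, up to errors that are small in $L^1$.

The stability result needed to use this information is proved in §4. It builds on the argument of De Lellis, Otto and Westdickenberg [9], which Lamy and Otto [18] made quantitative for bounded solutions. To handle $L^1$ errors at the critical exponent $4$, we add a Lipschitz truncation argument in the spirit of Lewis [20]. Existence is treated in §3, and the theorems are proved in §6.

We use the following notation:
$$
n=\rho-1,\quad a=\tfrac12(n+m),\quad b=\tfrac12(n-m),\quad z=|n|+|m|,
$$
$$
\tilde p=p-1/\gamma,\quad \pi=\tilde p-n\ge0,\quad \Sigma=\rho u^2+\pi,\quad J=u(e+\tilde p).
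$$
A state is *small* if $z\le1/2$ and *large* otherwise. The indicators of these two sets are $1_s$ and $1_l$, and
$$
W=z^41_s+(1+\rho^{\gamma+1})1_l.
$$
We have $e\approx\Sigma\approx z^21_s+(1+\rho u^2+\rho^\gamma)1_l$ and $z\lesssim\sqrt e+e$. Constants may depend on $\gamma$, $M$ and an upper bound for $E$. The symbol $\lessapprox$ allows an additional fixed power of a logarithmic parameter $L$, specified in §4 and §5.

## §2. Entropy pairs and a coercive determinant

From now on we subtract from $\eta^g,q^g,S^g$ their values at $\bar U$. This does not change (1.4). Recall from [22] that $\eta^g$ is convex in $U$ if $g$ is convex, and that
$$
Dq^g\cdot r_\pm=(u\pm c)\,D\eta^g\cdot r_\pm,\qquad r_\pm=(1,u\pm c).\tag{2.1}
$$
Differentiating (1.3) gives
$$
D\eta^g=\int\big(g+(cs-u)g',\ g'\big)d\nu,\qquad S^g=q^g-u\,U\cdot D\eta^g.\tag{2.2}
$$

Call $g$ *quadratic* if $D\eta^g(\bar U)=0$. Every $g$ becomes quadratic after subtracting an affine function. For example, $\xi^2/2-1/(\gamma-1)$ is quadratic and has $(\eta,q,S)=(e,J,0)$. Directly from (1.3),
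$$
|\eta^g|+|q^g|+|S^g|\le C_ge\qquad\text{for quadratic }g\in\mathcal G.\tag{2.3}
$$
If $g$ is supported in a fixed interval and $\|g\|_{C^1}\le1$, then
$$
|\eta^g|\lesssim1+\rho,\qquad|q^g|\lesssim1+\rho c,\qquad|S^g|\lesssim1+\rho^\gamma.\tag{2.4}
$$

For quadratic $g$ put $\alpha_\pm=\int(1\pm s)g''(s/\theta)\,d\nu$. On small states,
$$
\begin{aligned}
\eta^g&=\alpha_+a^2+\alpha_-b^2+O(z^3),\qquad S^g=(\alpha_+-\alpha_-)ab+O(z^3),\\
q^g-\eta^g&=-2\alpha_-b^2+\tfrac23\kappa\alpha_+a^3+O(|b|z^2+z^4),
\end{aligned}\tag{2.5}
$$
with constants $O(\|g\|_{C^5})$. The quadratic terms follow from (2.1) and (2.2). For the coefficient of $a^3$, use the integral curve of $r_+$ through $\bar U$. On it $b=O(a^2)$ and $d(q-\eta)=(\kappa a+O(a^2))\,d\eta$. We also have
$$
\Sigma=\kappa a^2+O(|b|z+z^3).\tag{2.6}
$$

Let $I=[-1/\theta,1/\theta]$ and $\Delta=\{U:|u|+c/\theta\le1/\theta\}$. The set $\Delta$ is compact and convex, contains the vacuum, and has a corner at $\bar U$. Fix $\xi_0$ such that $|u|+c/\theta<\xi_0$ for all small states. Fix an even cutoff $\chi_*$ equal to $1$ near $[-\xi_0,\xi_0]$. Fix also an even convex $g_*\in\mathcal G$ that vanishes on $[-\xi_0,\xi_0]$ and has $g_*''\ge1$ on $\operatorname{supp}\chi_*'$.

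**Lemma 2.1.** *There are quadratic functions $k_\beta\in C_c^\infty$, $0<\beta<1$, supported in $\operatorname{supp}\chi_*$, whose pairs $(\eta,q)$ have the following properties.*

1. *As $\beta\to0$, $(\eta,q)\to-(n+m,\ n+m+\Sigma)$ uniformly on $\Delta$.*
2. *On $\Delta$, $0\le\eta\le Cz$ and $|q-\eta|\le Cz^2$, uniformly in $\beta$.*
3. *$\alpha_+\gtrsim1$ and $0\le\alpha_-\le\beta\alpha_+$. Moreover, $\|k_\beta\|_{C^5}\le C\beta^{-\lambda-5}$, and $k_\beta+C\beta^{-\lambda-5}g_*$ is convex.*

*Proof.* Take $\varphi\not\equiv0$ vanishing on $(-\infty,-1]$, with $0\le\varphi''\in C_c^\infty(-1,0)$. Set $g(\xi)=c_\beta\varphi((\theta\xi-1)/\beta)$, normalized by $\int g'(s/\theta)d\nu=1$. Then $c_\beta\approx\beta^{-\lambda}$, and $|g^{(i)}|\lesssim\beta^{-\lambda-i}$ on $I$. By (2.2), $D\eta^g(\bar U)=(d_\beta,1)$ with $d_\beta=1+O(\beta)$. Define
$$
k_\beta=\chi_*\cdot(g-d_\beta-\xi).
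$$
Property 3 is immediate.

On $\Delta$ we have $\theta\xi\le1-c(1-s)$, so $g(\xi)\neq0$ forces $c(1-s)\le\beta$. Since $\rho=c^{2\lambda+1}$, the first two integrals in (1.3) are bounded by
$$
Cc^{2\lambda+1}\beta^{-\lambda}\min\big(1,(\beta/c)^{\lambda+1}\big)\lesssim\beta^{1/2}.
$$
This proves property 1. Convexity gives $\eta\ge0$ on $\Delta$, so property 2 holds for large states.

On the convex set $\Delta\cap\{z\le1/2\}$, the integrals are taken over $1-s\lesssim\beta$, a set of $\nu$-measure $O(\beta^{\lambda+1})$. Hence $|D\eta|\le C$. For the same reason,
$$
D\eta^g\cdot r_-=\int\big(g-c(1-s)g'\big)d\nu
$$
has a uniformly bounded gradient. Since $D\eta(\bar U)=0$, we obtain $|D\eta\cdot r_-|\le Cz$. Now (2.1) gives $|D(q-\eta)|\le Cz$, and property 2 follows by integration. ∎

Write $[g,h]=\eta^gq^h-q^g\eta^h$. Fix a smooth $H\ge0$ that vanishes exactly on $I$ and equals $1$ for large $|\xi|$. Both $H$ and $\xi H$ are quadratic elements of $\mathcal G$.

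**Proposition 2.2.** *There are finitely many $g_i,h_i\in C_c^\infty$, with each $h_i$ quadratic, and a constant $K>0$ such that, for all states $U$,*
$$
\sum_i[g_i,h_i]+K[H,\xi H]\gtrsim W.
$$

*Proof. Step 1: states near $\bar U$.* Let $l_\pm=\chi_*\cdot(1\pm\xi)/2$. On small states, their pairs are $(a,a+\Sigma/2)$ and $(b,-b-\Sigma/2)$. Choose a quadratic $h_+\in C_c^\infty$ with $(\alpha_+,\alpha_-)=(1,0)$, and put $h_-(\xi)=h_+(-\xi)$. By (2.5) and (2.6),
$$
[l_+,h_+]-[l_-,h_-]=\tfrac\kappa6(a^4+b^4)+O(|ab|z^2+z^5),\qquad[h_-,h_+]=2a^2b^2+O(z^5).
$$
Adding a large multiple of the second expression to the first gives a function $D_0$ with $D_0\ge c_0z^4$ for $z\le z_0$, where $c_0,z_0>0$.

*Step 2: states in $\Delta$.* Let $k=\chi_*\cdot(\xi^2/2-1/(\gamma-1))$ and $\check k_\beta(\xi)=k_\beta(-\xi)$. Set
$$
D^\beta=[k,k_\beta-\check k_\beta]=[k,k_\beta](\rho,m)+[k,k_\beta](\rho,-m).
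$$
We record three properties of $D^\beta$.

First, on $\Delta$ we have $[k,k_\beta]=(e-J)\eta+e(q-\eta)$ and $e-J\ge-Cz^3$. Lemma 2.1 therefore gives $D^\beta\ge-C_0z^4$ on $\Delta$, uniformly in $\beta$.

Second, (2.5) gives $D^\beta=4(\alpha_+-\alpha_-)a^2b^2+O_\beta(z^5)\ge-C_\beta z^5$ on small states.

Third, $D^\beta$ converges uniformly on $\Delta$ to
$$
D^0=2|\tilde p|\Big(\frac{\pi}{2\theta}-\frac{\rho u^2}2\Big).
$$
This limit is positive on $\Delta\setminus\{\bar U\}$. At the vacuum this is clear. For $0<\rho<1$ it suffices to show that $\pi/(2\theta\rho)-(1-c)^2/(2\theta^2)>0$. This function vanishes at $\rho=1$, and its derivative is
$$
-\rho^{-2}\int_\rho^1\big(s^{1+\theta}-\rho^{1+\theta}\big)s^{\theta-1}ds<0.
$$

Choose $K_1$ so that $D_0+\frac12K_1D^0>0$ on $\Delta\cap\{z\ge z_0\}$. Then choose an integer $\ell$ with $K_1(C_0+1)/\ell\le c_0/2$. Successively choose $\beta_i$ and $z_i\in(0,z_{i-1})$, for $1\le i\le\ell$, such that
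$$
D^{\beta_i}\ge\tfrac12D^0\ \text{ on }\Delta\cap\{z\ge z_{i-1}\},\qquad D^{\beta_i}\ge-z^4/\ell\ \text{ on }\{z\le z_i\}.
$$
At each point of $\Delta$, at most one index $i$ is covered by neither inequality, and for that index we use the first property. Consequently,
$$
D_1=D_0+\frac{K_1}\ell\sum_iD^{\beta_i}\gtrsim z^4\qquad\text{on }\Delta\cup\{z\le z_\ell\}.
$$

*Step 3: all other states.* By (1.3),
$$
[H,\xi H]=\frac\theta2\rho^2\iint(\xi-\xi')^2H(\xi)H(\xi')\,d\nu(s)d\nu(s').
$$
This is nonnegative, and positive outside $\Delta$. For large $\rho$ it is at least $C^{-1}\rho^2c^2=C^{-1}\rho^{\gamma+1}$, uniformly in $u$. There it dominates $|D_1|\lesssim\rho^2c$.

The functions occurring in $D_1$ have compact support. Hence $D_1$ tends to its positive vacuum value as $\rho\to0$, uniformly in $u$. It equals that value if $\rho$ is bounded and $|u|$ is large enough.

The remaining states with $z\ge z_\ell$ form a compact set. On it $[H,\xi H]>0$ wherever $D_1\le0$. Thus $D_1+K[H,\xi H]\gtrsim W$ for large $K$. ∎

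We shall combine this with the interaction inequality of Varadhan and Tartar; see [14].

**Lemma 2.3.** *Let $\eta_i,q_i\in L^2(\mathbb R^2)$ have compact support, and suppose that $\partial_t\eta_i+\partial_rq_i=\mathfrak m_i$ are finite measures. Then*
$$
\Big|\iint(\eta_1q_2-q_1\eta_2)\Big|\le\|\eta_1\|_{L^\infty_tL^1_r}\|\mathfrak m_2\|+\|\eta_2\|_{L^\infty_tL^1_r}\|\mathfrak m_1\|.
$$

*Proof.* By mollification, assume that all functions are smooth. Put $Y=\int_{-\infty}^r\eta_1$. Then $\eta_1=Y_r$ and $q_1=-Y_t+\int_{-\infty}^r\mathfrak m_1$. Substitute and integrate by parts. ∎

## §3. Existence of entropy solutions

This section adapts the methods of [4, 5, 22] to obtain (E1)–(E3). It is not used later.

We use the compactness theorem of Chen and Perepelitsa [3] (see also [4, 5]), which holds for all $\gamma>1$. *Suppose that $\rho_j^{\gamma+1}+\rho_j^{\gamma+\theta}+\rho_j|u_j|^3$ is bounded in $L^1_{\rm loc}$, and that $\partial_t\eta^g(U_j)+\partial_xq^g(U_j)$ is precompact in $H^{-1}_{\rm loc}$ for each $g\in C_c^2$. Then a subsequence of $U_j$ converges almost everywhere.*

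**Proposition 3.1.** *Problem (1.1), (1.2) has an entropy solution.*

*Proof. Step 1: approximation.* For large $j$, let $A=x^2+j^{-2}$ on $\mathbb R$, so that $|A'/A|\le j$. Let $\mathfrak d\ge0$ be a smooth function of $(u,c)$, even in $u$. We require that it vanish for $|u|+c/\theta\le j/2$ and equal $j^2$ for $|u|+c/\theta\ge j$. Consider
$$
\partial_tU+\partial_x(m,\rho u^2+p)=-(A'u/A+\mathfrak d)U.
$$
As data take $U_0$, with $\rho_0$ extended evenly and $m_0$ oddly. Replace these data by $\bar U$ where $|x|<j^{-1/2}$ or $|u_0|+c_0/\theta>j/2$.

The source is a bounded multiple of $U$ on the region $|u|+c/\theta\le j$. It does not change $u$, and it does not increase $c$ on the boundary of this region. The region is therefore invariant when artificial viscosity is added. The vanishing viscosity construction of [21, 22], which is unaffected by such a term, gives a bounded solution $U_j$ with the symmetry of the data. For $g\in C^2$ it satisfies, with its initial data,
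$$
\partial_t(A\eta^g)+\partial_x(Aq^g)=A'S^g-A\mathfrak d\,U\cdot D\eta^g-\mu^j_g,\tag{3.1}
$$
where $\mu_g^j\ge0$ for convex $g$. Hence $|\mu_g^j|\le\|g''\|_\infty\mu^j$, where $\mu^j=\mu^j_{\xi^2/2}$.

On $\operatorname{supp}\mathfrak d$ we have $U\cdot De=e+\tilde p\approx\rho(u^2+c^2)$. Since $|J|\le C_je$, disturbances propagate at finite speed. Integrating the energy equation and using symmetry gives
$$
\int_0^\infty Ae(t)\,dx+\mu^j([0,t)\times(0,\infty))+\int_0^t\!\!\int_0^\infty A\mathfrak d(e+\tilde p)\le(1+j^{-1})E.\tag{3.2}
$$
The term containing $\mathfrak d$ in (3.1) is therefore bounded in $L^1$ if $g''$ is bounded. It is $O(1/j)$ in $L^1$ if $g'$ is bounded.

*Step 2: higher integrability.* Apply Lemma 2.3 to $(\rho,m)$ and $(m,\rho u^2+p)$, multiplied by $1_{[0,T]}(t)$ and by a cutoff in $x>0$. Their determinant is $\rho p$. This bounds $\rho_j^{\gamma+1}$ in $L^1_{\rm loc}([0,\infty)\times(0,\infty))$.

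Next consider $\xi|\xi|/2$. Its flux in (1.3) is at least $C^{-1}\rho(|u|^3+c^3)$. Indeed, $u\int\xi|\xi|d\nu$ and $c\int s\xi|\xi|d\nu$ are homogeneous, nonnegative, and not both zero. Its source in (1.3) equals
$$
\frac{\rho c}2\int s\operatorname{sgn}(\xi)\Big(\frac{c^2s^2}{\theta^2}-u^2\Big)d\nu=\frac{\rho c}2\int|s|\Big(\frac{c^2s^2}{\theta^2}-u^2\Big)_+d\nu\ge0.
$$
Subtract an affine function to obtain a quadratic $g$, which is admissible in (3.1) by approximation. Then
$$
|\eta^g|\le e,\qquad S^g\ge-Ce,\qquad q^g\ge C^{-1}\rho(|u|^3+c^3)-C(1+e).
$$
Test (3.1) on $[0,T]$ with a bounded nondecreasing function of $x$ supported in $(0,\infty)$. By (3.2), $\rho_j|u_j|^3+\rho_j^{\gamma+\theta}$ is bounded in $L^1_{\rm loc}$.

*Step 3: the limit.* For $g\in C_c^2$, the distribution $\partial_t\eta^g+\partial_xq^g$ is locally bounded as a measure. The pair $(\eta^g,q^g)$ is bounded in $L^s_{\rm loc}$ for some $s>2$, because it is $O(1+\rho)$ for $\gamma\le3$ and $O(1+\rho^{1+\theta})$ for $\gamma>3$. Interpolation gives compactness in $H^{-1}_{\rm loc}$.

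A subsequence therefore converges almost everywhere. By Step 2 we can pass to the limit in (3.1) for $g\in\mathcal G$, which gives (E3). By (3.2), the functions $AU_j(t)$ are locally equi-integrable, also at $x=0$. They are weakly equicontinuous in $t$ by the equations. This gives (E2) and, by convexity of $e$, (E1). ∎

## §4. Stability for the asymptotic equation

**Proposition 4.1.** *There is $\delta_1\in(0,1)$ such that the following holds for small $\sigma>0$ and $|\ln\sigma|\le L\le|\ln\sigma|^3$. On $\Omega=(-1,3)\times(-2L,2L)$, let $F\in W^{1,1}\cap C$ and $V\in L^4$ be functions of $(\tau,y)$ such that:*

1. *$|F|\le L$, $\iint V^4\le L^2$, and $|F(X)-F(X')|\le L|X-X'|^{1/3}+\sigma$ for $|X-X'|\le1$.*
2. *The function $f=|F_y-V|+|F_\tau-\frac\kappa2V^2|$ satisfies $\iint f\le\sigma$.*
3. *For all compactly supported Lipschitz functions $\zeta\ge0$,*
$$
\iint\mathcal L\zeta\ge-\sigma\|\zeta\|_{W^{1,\infty}},\qquad\text{where }\mathcal L\zeta=V^2\zeta_\tau-\tfrac23\kappa V^3\zeta_y.
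$$

*Then, for $1\le\tau_1\le2$,*
$$
|F(\tau_1,0)-F^*|\le\sigma^{\delta_1},\qquad\text{where }F^*=\max_{|y|\le L}\Big(F(0,y)-\frac{y^2}{2\kappa\tau_1}\Big).
$$

*Proof. Step 1: truncation.* We use the Lipschitz truncation theorem ([1]; [12, §6.6.3]). For $G\in W^{1,1}(\mathbb R^2)$ and $A>0$, it gives a $CA$-Lipschitz function that differs from $G$ on a set of measure at most $CA^{-1}\int_{|\nabla G|>A}|\nabla G|$.

Let $K$ be a large constant and $j_*=\lfloor|\ln\sigma|/(20\ln K)\rfloor$. Choose rectangles
$$
\Omega=\Omega_0\supset\Omega_0'\supset\Omega_1\supset\dots\supset\Omega_{j_*}\supset\Omega_{j_*}'\supset[-\tfrac12,\tfrac52]\times[-\tfrac32L,\tfrac32L],
$$
with consecutive boundaries at distance $\gtrsim1/L$. For $\sigma^{-1/20}\le\Lambda\le\sigma^{-1/5}$ set
$$
\Phi_j(\Lambda)=\Lambda\iint_{\Omega_j\cap\{|V|>\Lambda\}}|V|^3\le L^2.
$$

Multiply $F$ by a cutoff supported in $\Omega_j$ and equal to $1$ on $\Omega_j'$. Apply the truncation theorem in the variables $(\Lambda^2\tau,\Lambda y)$, with $A$ a large constant. We obtain a function $F_\Lambda$ with $|\partial_\tau F_\Lambda|\lesssim\Lambda^2$ and $|\partial_yF_\Lambda|\lesssim\Lambda$. The subset $\mathcal B$ of $\Omega'_j$ where $F_\Lambda\ne F$ or $|V|>\Lambda$ satisfies
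$$
\Lambda^4|\mathcal B|\lesssim\Phi_j(\Lambda)+\sigma^{1/5}.
$$
With $Z=\partial_yF_\Lambda$ and all norms in $L^1(\Omega_j')$, it follows that
$$
\begin{aligned}
&\Lambda^2\|\partial_\tau F_\Lambda-\tfrac\kappa2Z^2\|+\Lambda^2\|Z^2-V^2\|+\Lambda\|Z^3-V^3\|\\
&\qquad+\|\mathcal LF_\Lambda+\tfrac\kappa6V^41_{|V|\le\Lambda}\|\lesssim\Phi_j(\Lambda)+\sigma^{1/5}.
\end{aligned}\tag{4.1}
$$
Indeed, each integrand is $O(\Lambda^4+\Lambda|V|^31_{|V|>\Lambda})$ on $\mathcal B$ and $O(\Lambda^3f)$ elsewhere.

Every rectangle in $\Omega_j'$ of size $\Lambda^{-9/4}\times\Lambda^{-5/4}$ has a point outside $\mathcal B$. By hypothesis 1,
$$
|F_\Lambda-F|\lessapprox\Lambda^{-1/4}\le\sigma^{1/80}\qquad\text{on }\Omega'_j.\tag{4.2}
$$

*Step 2: a good truncation level.* Let $\Lambda<\Lambda'$, and let $\chi$ be a cutoff supported in $\Omega'_j$ and equal to $1$ on $\Omega_{j+1}$. Use $\zeta=\chi\cdot(F_{\Lambda'}-F_\Lambda+\sigma^{1/90})\ge0$ in hypothesis 3. By (4.1) and (4.2),
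$$
\iint_{\Omega_{j+1}}V^41_{\Lambda<|V|\le\Lambda'}\le C\Phi_j(\Lambda)+C\Phi_j(\Lambda')+\sigma^{1/100},\tag{4.3}
$$
where $C$ is independent of $K$ and $L$.

Put $\Lambda_j^-=K^j\sigma^{-1/20}$ and $\Lambda_j^+=K^{-j}\sigma^{-1/5}$. Define
$$
Y_j=\iint_{\Omega_j\cap\{|V|>\Lambda_j^-\}}|V|^3\min(|V|,\Lambda_j^+)\ \ge\ \int_{\Lambda_j^-}^{\Lambda_j^+}\Phi_j(\Lambda)\frac{d\Lambda}\Lambda.
$$
There are $\Lambda\in[\Lambda_j^-,\Lambda_{j+1}^-]$ and $\Lambda'\in[\Lambda_{j+1}^+,\Lambda_j^+]$ at which $\Phi_j\le Y_j/\ln K$. The quantity $Y_{j+1}$ is at most the left side of (4.3) plus $\Phi_j(\Lambda')$. For $K$ large, therefore,
$$
Y_{j+1}\le\tfrac12Y_j+\sigma^{1/100}.
$$
Hence $Y_{j_*}\le2^{-j_*}L^2+2\sigma^{1/100}$.

Choose $\Lambda$ with $\Phi_{j_*}(\Lambda)\le Y_{j_*}$ and put $G=F_\Lambda$. The left sides of (4.1) and (4.2) are now at most $\sigma_1=\sigma^{c_1}$, for a fixed $c_1\in(0,1/100)$.

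*Step 3: the upper bound.* Put $\sigma_2=\sigma_1^{1/4}$ and $T=\tau_1+3\sigma_2-\tau$. Define
$$
\phi=F^*+2L^2\sigma_2+\frac{y^2}{2\kappa T},\qquad v=\phi_y,\qquad w=G-\phi.
$$
Then $\phi_\tau=\frac\kappa2v^2$. On the rectangle $0\le\tau\le\tau_1+2\sigma_2$, $|y|\le L$, we have $w\le0$ along $\tau=0$ and $|y|=L$. Hence $\zeta=(T-\sigma_2)w_+$, extended by zero, is Lipschitz. It satisfies $|\zeta|+|\zeta_y|\lesssim\Lambda$ and $|\zeta_\tau|\lesssim\Lambda^2$, and $|v|+|v_y|\le\Lambda$ on its support.

Hypothesis 3 and (4.1) give
$$
\iint\big(Z^2\zeta_\tau-\tfrac23\kappa Z^3\zeta_y\big)\ge-C\sigma_1.
$$
Since $Z=G_y$, (4.1) also gives
$$
\iint\big(Z(v\zeta)_\tau-\tfrac\kappa2Z^2(v\zeta)_y\big)=O(\sigma_1).
$$
Subtract twice the second relation from the first. Using $v_\tau=\kappa vv_y$, $\kappa v_y=1/T$ and $Z-v=w_y$, we obtain
$$
\iint\Big(w_y^2(\zeta_\tau-\kappa v\zeta_y)-\tfrac23\kappa w_y^3\zeta_y+\frac{w_y^2\zeta}T\Big)\ge-C\sigma_1.
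$$
Now $w_\tau-\kappa vw_y=\frac\kappa2w_y^2+(G_\tau-\frac\kappa2Z^2)$. The terms containing the factor $w_+$ add up to $-\sigma_2w_y^2w_+/T\le0$. Thus
$$
\frac\kappa6\iint_{\{\zeta>0\}}(T-\sigma_2)\,w_y^4\le C\sigma_1.
$$
For some $\tau\in[\tau_1,\tau_1+\sigma_2]$ we therefore have $w_+(\tau,0)\lesssim L\sigma_1^{1/8}$. By hypothesis 1, $F(\tau_1,0)-F^*\lessapprox\sigma_1^{1/12}$.

*Step 4: the lower bound.* For $|v|\le L$ we have $F_\tau+vF_y\ge-v^2/(2\kappa)-Lf$. Integrate along the segment from a maximizer $(0,y)$ to $(\tau_1,0)$. Then average over translations of length at most $\sqrt\sigma$ in $y$. Hypotheses 1 and 2 give $F^*-F(\tau_1,0)\lessapprox\sigma^{1/6}$. ∎

## §5. Estimates far from the origin

Let $U$ be an entropy solution. Extend it by $\bar U$ to $\{t<0,\ r>M\}$, so that (1.4) holds on $\mathbb R\times(M,\infty)$. Define
$$
\psi=-\int_r^\infty m\,ds,\qquad\Pi=\Sigma-\int_r^\infty\frac{2\rho u^2}s\,ds.
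$$
The energy bound gives
$$
|r\psi|\lesssim\sqrt{Er}+E/r,\qquad0\le\Sigma-\Pi\le4E/r^3.\tag{5.1}
$$
Integrating the momentum equation from infinity gives $\psi_t=-n-\Pi$.

By the mass equation, the form $rn\,dr-(rm+\psi)\,dt$ is closed. Let $X$ be its continuous primitive with $X(0,r)=0$ for $r>M$. Averaging over $[r,r+1]$ and using the energy bound shows that $X(t,r)\to0$ as $r\to\infty$. Thus $F=-(X+r\psi)/2$. With $B=(X-r\psi)/2$ we have
$$
\begin{gathered}
F_t+F_r=B_t-B_r=\tfrac12r\Pi,\qquad F+B=-r\psi,\\
F_r=-ra-\psi/2,\qquad B_r=rb-\psi/2.
\end{gathered}\tag{5.2}
$$
In particular, $F-2E/r$ is nondecreasing along the outgoing lines $t-r=\text{const}$.

**Lemma 5.1.** *Let $0<\ell\le r_1\le r_2$. At a fixed time, $F$ and $B$ oscillate on $[r_1,r_1+\ell]$ by at most $C(\sqrt{E\ell}+E/r_1)$. Between the radii $r_1$ and $r_2$, the change of $F$ along an outgoing line, or of $B$ along an incoming line, is at most*
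$$
C\Big(\sqrt{E\ell}+\frac E{r_1}+\frac E\ell\ln\frac{r_2}{r_1}\Big).
$$
*Here $C$ depends only on $\gamma$.*

*Proof.* The first claim follows from (5.1), (5.2) and $z\lesssim\sqrt e+e$. For the second, average the transport equations over $[r,r+\ell]$ and use $\int_r^{r+\ell}s|\Pi|\,ds\lesssim E/r$. ∎

From now on $R$ is large, $t_0\in\mathbb R$ is arbitrary, and
$$
Q_k=\{|t-t_0|<kR,\ R/k<r<kR\}.
$$
Let $\chi$ be a cutoff supported in $Q_{100}$ with $|\nabla\chi|\lesssim1/R$, and let $g\in\mathcal G$ be quadratic. Then (1.4) and (2.3) give
$$
\|\chi\eta^g\|_{L^\infty_tL^1_r}+\|\partial_t(\chi\eta^g)+\partial_r(\chi q^g)\|\le C_gR^{-2},\qquad\iint_{Q_{100}}e\lesssim R^{-1}.\tag{5.3}
$$

**Lemma 5.2.** *Suppose that $|X-X_0|+|r\psi|\le A$ on $Q_{100}$, for constants $X_0$ and $A\ge1$. Then*
$$
\iint_{Q_{50}}W\,dr\,dt\lesssim AR^{-3}.
$$
*One can always take $A=C\sqrt R$.*

*Proof.* Take $\chi=1$ on $Q_{50}$. Multiply all the pairs in Proposition 2.2 by $\chi$ and mollify. We first bound the integral of each resulting determinant. By bilinearity, its first entry may be assumed to be quadratic, or $1$, or $\xi$.

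If both entries are quadratic, Lemma 2.3 and (5.3) give $O(R^{-4})$. For $g=1$ and $g=\xi$, the pairs are $(n,m)$ and $(m,n+\Sigma)$. After multiplication by $\chi$ they equal $(Y_r,-Y_t)+O(AR^{-2})$, with $Y=\chi(X-X_0)/r$ and $Y=\chi\psi$ respectively. Since $|Y|\lesssim A/R$, integration by parts and (5.3) give $O(AR^{-3})$.

Now remove the mollification. Pairs with $g\in C_c^\infty$ belong to $L^2_{\rm loc}$ by (2.4) and (E1), so their determinants converge in $L^1$.

For $[H,\xi H]$ we use Fatou's lemma. Let $\omega$ be the positive measure $\chi\rho H(\xi)\,d\nu$ times the mollifier, and put $v=u+cs$. The mollified determinant is
$$
\frac12\iint(v-v')(\xi-\xi')\,d\omega\,d\omega'\ge-\frac14\int d\omega\int(v-\xi)^2d\omega.
$$
Since $|v-\xi|\lesssim c$, its negative part is bounded by a constant times the product of the mollifications of $\chi\rho$ and $\chi\rho^\gamma$. That product converges in $L^1$ by (E1). So Fatou's lemma applies, and Proposition 2.2 gives the estimate.

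Finally, $|r\psi|\lesssim\sqrt R$, and $X$ oscillates by $O(\sqrt R)$ at each time. The mean of $X$ over $[R,2R]$ has time derivative $O(R^{-1/2})$. This proves the last assertion. ∎

The function $W$ does not control fast jets of low density. The next lemma does.

**Lemma 5.3.** *We have $\iint_{Q_{50}}e1_l\,dr\,dt\lesssim R^{-3/2}$. Moreover,*
$$
\mu_{g_*}(Q_{25})+\operatorname*{ess\,sup}_{|t-t_0|<25R}\int_{R/25}^{25R}r^2\eta^{g_*}dr\lesssim R^{-1/2}.\tag{5.4}
$$

*Proof.* Let $g_1$ be smooth, equal to $0$ on $[-1,1]$ and to $\xi$ outside $[-2,2]$. Put $K=\sqrt R$ and $g=K^2g_1(\xi/K)$, so that $\|g''\|_\infty\le C$. The functions $\eta^g,q^g,S^g$ vanish on small states. On large states, (1.3) gives
$$
|\eta^g|\lesssim e,\qquad q^g\ge K\rho u^2-CK^3W,\qquad|S^g|\lesssim K^2W.
$$
For the last bound, write $g-ug'=(g-\xi g')+csg'/\theta$.

Test (1.4) with $\vartheta(t)\omega(r)$. Here $\vartheta$ is a cutoff at scale $R$, equal to $1$ for $|t-t_0|\le50R$. The function $\omega$ increases from $0$ to $1$ on $[R/100,100R]$, with $\omega'\approx1/R$ on $[R/50,50R]$. This test function is admissible by (2.3). Cover its support by dyadic boxes, and use Lemma 5.2 with $A$ a constant times the square root of the radius. We obtain
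$$
KR\iint_{Q_{50}}\rho u^21_l\lesssim1+K^3R^{-3/2}+K^2\sum_{i\ge0}(2^iR)^{-3/2}\lesssim1.
$$
Since $e1_l\lesssim\rho u^21_l+W$, the first claim follows.

For (5.4), test (1.4) for $g_*$ with a cutoff supported in $Q_{50}$. Both quantities on the left of (5.4) are bounded by $CR\iint_{Q_{50}}e1_l$. ∎

Write $\mathcal F(\tau,y)$ for $F$ expressed in the variables $\tau=\ln r$ and $y=t-r$. Put $\tau_0=\ln R$, $y_0=t_0-R$ and $L=(\ln R)^2$.

**Proposition 5.4.** *There is $\delta>0$ such that, if $R$ is large and $|F|+|B|\le L$ on $Q_{100}$, the following hold.*

*(a) For $1\le\tau_1\le2$,*
$$
\Big|\mathcal F(\tau_0+\tau_1,y_0)-\max_{|y|\le L}\Big(\mathcal F(\tau_0,y_0+y)-\frac{y^2}{2\kappa\tau_1}\Big)\Big|\le R^{-\delta}.
$$

*(b) If in addition $\mu(Q_{25})\le1/R$, then*
$$
\Big|\mathcal F(\tau_0,y_0)-\min_{|y|\le L}\Big(\mathcal F(\tau_0+1,y_0+y)+\frac{y^2}{2\kappa}\Big)\Big|\le R^{-\delta}.
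$$

*(c) $|B(t_0,R)|\le\sup_{t\le t_0-R}|B(t,eR)|+R^{-\delta}$.*

*Proof.* Let $\Omega=\{|\tau-\tau_0|<3,\ |y-y_0|<2L\}\subset Q_{25}$. Lemma 5.2, (5.3) and the Cauchy–Schwarz inequality give
$$
\iint_{Q_{50}}W\,dr\,dt\lesssim LR^{-3},\qquad\iint_{Q_{50}}z^31_s\,dr\,dt\lessapprox R^{-2}.\tag{5.5}
$$
The pair of $h_-$ from §2 satisfies $\eta-q\ge(2b^2-Cz^3)1_s-CW1_l$. Cut it off inside $Q_{50}$, with a cutoff equal to $1$ on $Q_{25}$. Test its divergence against $\max(-2L,\min(y-y_0,2L))$. By (5.3) and (5.5),
$$
\iint_\Omega b^21_s\,dr\,dt\lessapprox R^{-2}.\tag{5.6}
$$

Set $V=ra1_s$. In the rest of the proof, norms are taken in $L^1(\Omega,d\tau\,dy)$; recall that $dr\,dt=r\,d\tau\,dy$. Hypothesis 1 of Proposition 4.1 follows from (5.5) and Lemma 5.1, with $\ell=|\tau-\tau'|^{2/3}$ along outgoing lines.

By (5.2), $\mathcal F_y=ra+(\psi+r\Pi)/2$ and $\mathcal F_\tau=r^2\Pi/2$. Hence (2.6), (5.1), (5.5), (5.6) and Lemma 5.3 give
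$$
\|\mathcal F_y-V\|+\|\mathcal F_\tau-\tfrac\kappa2V^2\|\lessapprox R^{-1/2}.\tag{5.7}
$$

Choose $\beta$ by $\beta^{-\lambda-5}=R^{1/4}$, and put $\sigma=\sqrt\beta$. Let $(\eta,q,S)$ belong to $h=k_\beta/\alpha_+$. Equation (1.4) reads
$$
\iint\big(r^2q\,\zeta_\tau+r^3(\eta-q)\zeta_y+2r^2S\zeta\big)d\tau\,dy=\int\zeta\,d\mu_h.\tag{5.8}
$$
By (2.4), (2.5) and Lemma 2.1,
$$
\begin{aligned}
\|r^3(\eta-q)+\tfrac23\kappa V^3\|&\lesssim R^2\iint_\Omega\big(\beta b^21_s+R^{1/4}(|b|z^21_s+W)\big)dr\,dt\\
&\lessapprox\beta+R^{-1/4}.
\end{aligned}
$$
The other terms are estimated in the same way. Altogether,
$$
\|r^2\eta-V^2\|+\|r^2q-V^2\|+\|r^3(\eta-q)+\tfrac23\kappa V^3\|+\|r^2S\|\lessapprox\beta.\tag{5.9}
$$
Since $h+CR^{1/4}g_*$ is convex, (5.4) gives
$$
(\mu_h)_-(Q_{25})\lesssim R^{-1/4}.\tag{5.10}
$$
Thus Proposition 4.1 applies. It proves (a), with $\delta$ defined by $R^{-\delta}=\sigma^{\delta_1}$.

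Under the assumption of (b), the total variation of $\mu_h$ on $Q_{25}$ is $O(R^{-3/4})$. Proposition 4.1 then applies to $-\mathcal F(\tau_0+1-\tau,y_0+y)$ and $-V(\tau_0+1-\tau,y_0+y)$, which proves (b). Only the smallness of the positive part of $\mu_h$ is needed here.

For (c), consider $\tilde U(t,r)=(\rho,-m)(-t,r)$, whose outgoing potential is $\tilde F(t,r)=-B(-t,r)$. It satisfies (1.4) with the signs of the convex entropy productions reversed. So (5.5)–(5.9) hold for $\tilde U$, and (5.10) holds for the positive part. The conclusion of (b) therefore holds for $\tilde F$. This implies (c), because $(e-1)R-L\ge R$. ∎

## §6. Convergence to the N-wave and proofs of Theorems 1.1 and 1.2

**Lemma 6.1.** *For large $R$, large $\tau$, and $\tau'\ge\tau+1$,*
$$
\sup_t|B(t,R)|\lesssim R^{-\delta},\qquad\|\mathcal F(\tau')-\mathcal H_{\tau'-\tau}\mathcal F(\tau)\|_{L^\infty(\mathbb R)}\lesssim e^{-\delta\tau}.\tag{6.1}
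$$
*Moreover, $F$ is uniformly bounded for large $r$.*

*Proof.* Put $\mathcal B(R,T)=\sup_{t\le T}|B(t,R)|$. The function $F+B$ is bounded on $r=1$, and $F,B$ are bounded on $\{t=0,\ r\ge1\}$. Follow outgoing and incoming lines, reflecting at $r=1$, and use Lemma 5.1 with $\ell=1$. This gives
$$
|F|+|B|\le2\mathcal B(eR,t_0+200R)+C\ln R\qquad\text{on }Q_{100}.\tag{6.2}
$$

Fix $T>0$, and set $R_i=e^iR$ and $T_i=T+200R_i$. If $R_i\ge T$, following incoming lines back to $t=0$ gives $\mathcal B(R_i,T_i)\le C_1$, with $C_1$ independent of $T$.

Suppose that $\mathcal B(R_{i+1},T_{i+1})\le C_1+1$. By (6.2), Proposition 5.4 applies at radius $R_i$ for all $t_0\le T_i$. Hence
$$
\mathcal B(R_i,T_i)\le\mathcal B(R_{i+1},T_{i+1})+R_i^{-\delta}.
$$
Downward induction gives $\mathcal B(R,T)\le C_1+1$ for all large $R$ and all $T$. By (6.2), Proposition 5.4 now applies on every box with $R$ large.

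Iterate (c) until the time is negative, where $B=0$. This proves the first estimate in (6.1). Since $|\mathcal F(\tau_0,\cdot)|\le L$, the maximum in (a) may be taken over $\mathbb R$. Iterating (a) and using that $\mathcal H$ is a contraction proves the second estimate, and hence the boundedness of $F$. ∎

Next we show that the interior of the flow cannot keep emitting pulses.

**Lemma 6.2.** *For large $\tau$, $\limsup_{y\to+\infty}|\mathcal F(\tau,y)|\lesssim e^{-\delta\tau}$.*

*Proof.* Since $\mu$ is finite, Proposition 5.4(b) applies at each fixed large radius for all sufficiently late times. Iterate it $k$ times. For $y$ large, depending on $\tau$ and $k$,
$$
\mathcal F(\tau,y)=\inf_{y'}\Big(\mathcal F(\tau+k,y')+\frac{(y-y')^2}{2\kappa k}\Big)+O(e^{-\delta\tau}).
$$
As $\mathcal F$ is bounded, the infimum is a Lipschitz function of $y$ with constant $O(k^{-1/2})$. Letting $k\to\infty$, we obtain for every $T>0$
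$$
\limsup_{y\to\infty}\ \operatorname*{osc}_{[y,y+T]}\mathcal F(\tau,\cdot)\le Ce^{-\delta\tau}.
$$

It remains to estimate time averages of $F=-r\psi-B$. The energy bound gives $|\int_0^rn\,s^2ds|\lesssim r^{3/2}$ for $r\ge1$. By (E2), the integral of $m(\cdot,r)$ over any time interval is $O(r^{-1/2})$. Split the integral defining $\psi$ at $s=T$. For $T\ge r$ this gives
$$
\Big|\frac1T\int_t^{t+T}\psi(t',r)\,dt'\Big|\lesssim T^{-1/2}.
$$
Let $T\to\infty$ and use the bound for $B$ in (6.1). ∎

*Proof of (1.5).* We have $\mathcal F(\tau,y)=0$ for $y\le-e^\tau$. The semigroup $\mathcal H$ preserves suprema, so (6.1) shows that $\sup_y\mathcal F(\tau,y)$ has a finite nonnegative limit. Since $F-2E/r$ is nondecreasing along outgoing lines, this limit is $P$.

Fix a large $\tau$. By Lemma 6.2, there is $G\in C_c(\mathbb R)$ with $\|\mathcal F(\tau)-G\|_\infty\lesssim e^{-\delta\tau}$. Then $|\max G-P|\lesssim e^{-\delta\tau}$. The formula for $\mathcal H$ shows that
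$$
\mathcal H_{\tau'-\tau}G(y)-\Big(\max G-\frac{y^2}{2\kappa\tau'}\Big)_+\to0
$$
uniformly in $y$ as $\tau'\to\infty$. Apply (6.1), and then let $\tau\to\infty$. ∎

*Proof of (1.6).* By weak continuity in time and weak lower semicontinuity of the $L^1$ norm, we may omit a null set of times. Let $R=\lfloor t\rfloor$, and use the notation of the proof of Proposition 5.4 with $t_0=R$. Write $r=t-x\sqrt{\ln R}$, and put
$$
V_t(x)=\sqrt{\ln R}\;ra\,1_{\{z\le R^{-1/2}\}},\qquad V_\infty(x)=\frac d{dx}\Big(P-\frac{x^2}{2\kappa}\Big)_+.
$$
The states with $z>R^{-1/2}$ contribute only $O(R^{-1/2})$ to $\int_{R/2}^{2R}z\,r\,dr$. Hence (5.2) and (1.5) imply that $V_t\to V_\infty$ in distributions. We upgrade this to strong convergence.

Let $0\le\chi_0\in C_c^\infty$, $\chi(y)=\chi_0(y/\sqrt{\ln R})$ and $\ell=R^{-\delta/4}$. Test (1.4) for $h$ on the time interval $[t-\ell R,t]$, using $\chi(y)$ times a weight that increases linearly from $0$ to $1$. The support lies in a rectangle $\Omega'=[\tau_-,\tau_+]\times\operatorname{supp}\chi$ with $\tau_+-\tau_-=(1+o(1))\ell$. By Hölder's inequality, $\iint_{\Omega'}|V|^3d\tau\,dy\lessapprox\ell^{1/4}$. Therefore (5.9) and (5.10) give, for some $\delta'>0$,
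$$
\int\chi\,r^2\eta^h(t,r)\,dr\le\frac{1+o(1)}\ell\iint_{\Omega'}\chi V^2\,d\tau\,dy+O(R^{-\delta'}).\tag{6.3}
$$
The entropy $\eta^h+CR^{1/4}\eta^{g_*}$ is nonnegative. By (2.5), it is at least $a^2-CR^{-1/4}z^2$ when $z\le R^{-1/2}$. In view of (5.4), the left side of (6.3) is at least
$$
(\ln R)^{-1/2}\int\chi_0V_t^2\,dx-CR^{-1/4}.
$$

To evaluate the right side, let $G(\tau)=\mathcal H_{\tau-\tau_0/2}\mathcal F(\tau_0/2)$. Then $G_\tau=\frac\kappa2G_y^2$ almost everywhere, and $|G-\mathcal F|\lesssim R^{-\delta/2}$ on $\Omega'$. Integrating in $\tau$ and using (5.7), we find
$$
\Big|\iint_{\Omega'}\chi\,(V^2-G_y^2)\,d\tau\,dy\Big|\lessapprox R^{-\delta/2}.
$$
For $\tau\in[\tau_-,\tau_+]$, the functions $x\mapsto G(\tau,x\sqrt{\ln R})$ are uniformly semiconvex. By (1.5) they converge locally uniformly to $(P-x^2/(2\kappa))_+$, so their derivatives converge in $L^2_{\rm loc}$. We conclude that
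$$
\limsup_{t\to\infty}\int\chi_0V_t^2\,dx\le\int\chi_0V_\infty^2\,dx.
$$
Thus $V_t\to V_\infty$ in $L^2_{\rm loc}$, and $\int|a-N|\,r\,dr\to0$ over the interval in (1.6).

Repeat this argument with $h(-\xi)$ and the incoming strip through $(R,R)$, using (5.7) and (5.9) for $\tilde U$. Since $|B|\lesssim R^{-\delta}$, the comparison function $G$ is now zero. Hence $\int|b|\,r\,dr\to0$ over the same interval. As $n=a+b$ and $m=a-b$, (1.6) follows. ∎

*Proof of Theorem 1.1.* It remains to show that (1.7) implies $P>0$. Let $\Phi(t,s)=\int_s^\infty F(t,r)\,dr$, which converges by (5.1) and (5.2). The integral in (1.7) equals $4\Phi(0,s)$. By (5.2) and Fubini's theorem,
$$
(\partial_t+\partial_s)\Phi=\frac12\int_s^\infty r\Big(\pi+\frac{s^2}{r^2}\rho u^2\Big)dr\ge0.
$$
Suppose that $P=0$, so that $F\le2E/r$ everywhere. For fixed $\omega>0$ and large $T$,
$$
\begin{aligned}
\Phi(0,s)\le\Phi(T,s+T)&\le2E\omega+\Phi(T,(1+\omega)T)\\
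&\le2E\omega+C\int_0^T\!\!\int_{t+\omega T}^\infty re\,dr\,dt.
\end{aligned}\tag{6.4}
$$
Summing Lemmas 5.2 and 5.3 over dyadic boxes, with the Cauchy–Schwarz inequality for $z^3$, gives
$$
\int_0^T\!\!\int_{\omega T/2}^\infty r\,(z^31_s+e1_l)\,dr\,dt\le C_\omega T^{-1/2}.\tag{6.5}
$$

Choose a convex quadratic $g\in\mathcal G$ with $(\eta^g,q^g,S^g)=(e,J,0)$ on small states. Test (1.4) with a nondecreasing function of $(r-t)/T$ that rises from $0$ to $1$ on $[\omega/2,\omega]$. Since $J-e\le Cz^3$ on small states, (6.5) yields
$$
\int_{t+\omega T}^\infty r^2e1_s\,dr\le C_\omega T^{-1/2}\qquad\text{for a.e. }t\le T.
$$
Together with (6.5), this shows that the last term in (6.4) tends to zero as $T\to\infty$. Letting $\omega\to0$ gives $\Phi(0,s)\le0$, contrary to (1.7). ∎

*Proof of Theorem 1.2.* Here $E\lesssim\varepsilon^2$, and the constants in (6.1) are uniform in $\varepsilon$. The function $F_0$ is Lipschitz and vanishes for $|y|>M$. At time zero,
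$$
F(0,r)=\varepsilon F_0(-r),\qquad B(0,r)=-\varepsilon F_0(r).
$$
Put $\ell=\varepsilon^{2/3}$, $R=\varepsilon^{-2/\delta}$ and $\omega=\varepsilon^{4/3}|\ln\varepsilon|$.

Follow the incoming line from $(t,\ell)$ backward until it meets $t=0$ or $r=R$. Lemma 5.1 and (6.1) give $B(t,\ell)=-\varepsilon F_0(t+\ell)+O(\omega)$. By (5.1), $F+B=O(\omega)$ on $r=\ell$. Applying Lemma 5.1 along outgoing lines, we obtain
$$
F(t,r)=\varepsilon F_0(t-r)+O(\omega)\qquad\text{for }t\ge0,\ \ell\le r\le eR.
$$
For $0\le\tau\le1+\ln R$ we have $\|\mathcal H_\tau(\varepsilon F_0)-\varepsilon F_0\|_\infty\lesssim\varepsilon^2\tau\lesssim\omega$. Hence $\mathcal F(\tau)=\mathcal H_\tau(\varepsilon F_0)+O(\omega)$ in this range. The same holds for all larger $\tau$, by (6.1) started at $\ln R$ and the contraction property of $\mathcal H$.

Finally, $\mathcal H_\tau(\varepsilon F_0)=\varepsilon\mathcal H_{\varepsilon\tau}F_0$. Taking the supremum in $y$ and letting $\tau\to\infty$ gives the formula for $P$. ∎
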